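# Perfect groups of arbitrarily large weight, Dehn surgery, and contractible 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive integer is the weight (normal rank) of a finitely presented perfect group. The best lower bound previously known for such a group was 2, from Chen and Lodha's solution of Wiegold's problem. Our groups can be taken to have property (T), or to be fundamental groups of homology 3-spheres. We deduce that every homology cobordism class of closed oriented 3-manifolds contains hyperbolic manifolds of arbitrarily large Dehn surgery number, and that contractible 4-manifolds can require arbitrarily many 1-handles. The obstruction is a Borsuk–Ulam theorem for families of representations.

## 1. Introduction

The *weight* $w(G)$ of a group is the least number of elements that normally generate it. The *Dehn surgery number* $S_D(Y)$ of a closed connected oriented 3-manifold is the least number of components of a link in $S^3$ on which some Dehn surgery gives $Y$. Meridians normally generate a link group, so
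$$S_D(Y)\ge w(\pi_1Y).$$
This bound has been hard to use, because few lower bounds for weight are known beyond the rank of the abelianization.

### Previous results

**Weight.** Wiegold asked in 1976 whether every finitely generated perfect group has weight at most one (Kourovka Notebook, Problem 5.52). Chen and Lodha [CL] answered this in 2025: a free product of two nontrivial left-orderable groups has weight at least 2. They also obtained hyperbolic homology spheres whose groups have weight at least 2. To my knowledge, no finitely generated perfect group was known to have weight at least 3. Unbounded weight would follow from the Osin–Thom conjecture on $\ell^2$-Betti numbers [OT]. Fisher and Lodha [FL] disproved that conjecture for countable groups and left the finitely generated case open.

**Surgery.** Auckly [Au] found hyperbolic homology spheres with $S_D\ge2$ by obstructing simply connected definite fillings. Sato and Taniguchi [ST] extended his method to obtain irreducible toroidal manifolds with $S_D\ge 2$ homology cobordant to any lens space, and asked for hyperbolic examples with nontrivial homology. Daemi, Liu and Miller Eismeier [DLM] recently proved that $S_D$ is unbounded on hyperbolic homology spheres. Their lower bound is Frøyshov's instanton invariant $|q_3|$, which is constant on each homology cobordism class. For boundaries of homology balls, the best lower bound I know of is 2; see [Au, IPT].

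**Handles.** Casson observed that some contractible 4-manifolds require a 1-handle [Ki, Problem 4.18]. Homology spheres whose definite fillings need many handles were found in [ADHLP], again using a homology cobordism invariant.

### New results

A presentation is *balanced* if it has equally many generators and relations.

**Theorem A.** *For every $n\ge1$ there is a perfect group $\Gamma$, with a balanced presentation on $12n-8$ generators, such that any $n-1$ elements of $\Gamma$ lie in the kernel of an epimorphism onto a nonabelian finite simple group. In particular $w(\Gamma)\ge n$. Moreover, there is a finitely presented perfect group of weight exactly $n$.*

A perfect group on $d\geq 1$ generators has weight at most $d-1$, since a cyclic perfect group is trivial. So the largest weight of a $d$-generator perfect group grows linearly in $d$. The proof of Theorem A is short and independent of [CL].

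For 4-manifolds we need a bound that survives the addition of free generators. Let $F_c$ be the free group of rank $c$, and define the *stable weight*
$$sw(G)=\min_{c\ge0}\big(w(G*F_c)-c\big)\le w(G).$$

**Theorem B.** *For every $n$ there is a perfect group $\Gamma$ with a finite balanced presentation and $sw(\Gamma)\ge n$.*

**Theorem C.** *For every $n\ge1$ there is a finitely presented perfect group with Kazhdan's property (T) and weight exactly $n$.*

Thus large weight does not require a free product quotient or a positive first $\ell^2$-Betti number.

**Theorem D.** *Let $Y$ be a closed connected oriented 3-manifold and let $n\ge1$. There are infinitely many closed hyperbolic 3-manifolds $Y'$, smoothly homology cobordant to $Y$, with $sw(\pi_1Y')\ge n$. Each has the following properties.*

1. *$S_D(Y')\ge n$.*
2. *If $W$ is a compact connected smooth 4-manifold with boundary $Y'$, then every handle decomposition of $W$ has at least $(n+1-\chi(W))/2$ handles of index 1. If $W$ is simply connected, there are at least $n-b_2(W)$ of them.*

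*When $Y=S^3$, the manifolds $Y'$ can be chosen to bound smooth contractible 4-manifolds. Hence there are compact contractible 4-manifolds that require at least $n$ handles of index 1.*

For $Y=L(p,q)$ this gives the hyperbolic examples asked for in [ST, Question 1.5], with knots replaced by links of any prescribed number of components. We also show that for every $n$ some homology sphere has both weight and surgery number exactly $n$ (Proposition 6.1).

### The method and its sources

We build a perfect group with a family of representations, none of which has scalar image. The family is equivariant under a finite group that fixes no nonzero traceless matrix. The traceless part of a group element is then a section of a vector bundle. A nonzero Euler class forces any $n-1$ elements to be scalar in a common representation, so they cannot normally generate.

Topological arguments on representation spaces go back to Gerstenhaber and Rothaus [GR], and Howie [Ho] used an equivariant one to prove the Scott–Wiegold conjecture. Using powers of the Euler class of the adjoint bundle was suggested by the role of that class in the definition of $q_3$. Detecting weight in finite quotients was proposed by Chiodo [Ch]. The main new step is the construction of finitely generated *perfect* groups carrying such families.

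## 2. Preliminaries

We use three elementary facts.

**(F1)** If the image of $\varphi:A\to G$ normally generates $G$, then $w(A)\ge w(G)$ and $sw(A)\ge sw(G)$. Indeed, $\varphi$ and $\varphi*\mathrm{id}_{F_c}$ carry normal generating sets to normal generating sets.

**(F2)** A perfect group with generators $g_1,\dots,g_d$ is a quotient of a perfect group with a balanced presentation on $d$ generators. Indeed, write $g_i=c_i(g_1,\dots,g_d)$ with $c_i\in[F_d,F_d]$, and take $\langle x_1,\dots,x_d\mid x_i=c_i\rangle$.

**(F3)** Suppose $w(G)=N\ge n$ and $g_1,\dots,g_N$ normally generate $G$. Then $G/\langle\!\langle g_{n+1},\dots,g_N\rangle\!\rangle$ has weight exactly $n$. This quotient inherits finite presentability, perfectness and property (T).

Let a finite group $K$ act on a set $X$, and by automorphisms on a group $H$. The equivariant maps $X\to H$ form a group under pointwise multiplication.

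Call $U\subset X$ a *sheet* if $kU\cap U=\emptyset$ for all $k\ne1$. A map $\gamma:X\to H$ *lives on* $U$ if $\gamma=1$ outside $U$. If $\gamma$ lives on a sheet $U$, put
$$\gamma^\#(x)=\prod_{k\in K}k\cdot\gamma(k^{-1}x).$$
At most one factor is nontrivial, so the order is irrelevant. The map $\gamma^\#$ is the unique equivariant map that equals $\gamma$ on $U$ and equals $1$ outside $KU$. The following properties are immediate.

- The formula does not depend on the choice of $U$.
- On the maps living on any one sheet, $\gamma\mapsto\gamma^\#$ is a homomorphism.
- If $g$ is equivariant, then $g\gamma^\#g^{-1}=(g\gamma g^{-1})^\#$.
- If the actions and $\gamma$ are continuous, or are morphisms of varieties, then so is $\gamma^\#$.

Throughout Sections 3–5 we put $m=n-1$.

## 3. Proof of Theorem A

Let $K=(\mathbb Z/2)^2$ act on $X=S^{2m}\times S^m$ by the two antipodal maps. The quotient is $B=\mathbb{RP}^{2m}\times\mathbb{RP}^m$. Let the two generators of $K$ act on real $2\times2$ matrices, and hence on $SL_2(\mathbb R)$, by conjugation by
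$$\begin{pmatrix}1&0\\0&-1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
These matrices anticommute, so this defines an action of $K$.

**Lemma 3.1.** *For any continuous equivariant maps $g_1,\dots,g_m:X\to SL_2(\mathbb R)$, there is a point $x\in X$ at which every $g_i(x)$ is scalar.*

*Proof.* The space $V$ of traceless matrices has the basis
$$\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$
on which $K$ acts by its three nontrivial characters. The maps $g_i-\frac12\operatorname{tr}(g_i)I$ are equivariant, so together they define a section of the vector bundle $(X\times V^m)/K$ over $B$. In
$$H^*(B;\mathbb F_2)=\mathbb F_2[a,b]/(a^{2m+1},b^{m+1}),$$
the top Stiefel–Whitney class of this bundle is
$$\big(ab(a+b)\big)^m=a^{2m}b^m\ne0.$$
So the section has a zero. ∎

**Lemma 3.2.** *There is a perfect group $G$ of continuous equivariant maps $X\to SL_2(\mathbb R)$, generated by $4(3m+1)$ elements, such that at each point of $X$ some element of $G$ is non-scalar.*

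*Proof.* Triangulate $B$. For $0\le j\le3m$, let $B_j$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $j$-simplices. The sets $B_j$ cover $B$. Each is a disjoint union of contractible open sets, so it lifts homeomorphically to an open sheet $U_j\subset X$.

Shrink this cover of $B$ and apply Urysohn's lemma. This gives continuous functions $\lambda_j:X\to[1,\sqrt2]$, with $\lambda_j=1$ outside $U_j$, such that every $K$-orbit contains a point where some $\lambda_j$ equals $\sqrt2$. Put $f_j=\sqrt{\lambda_j-1}$, and write
$$u_+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad u_-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
Define
$$G=\big\langle\,u_\pm(f_j)^\#,\ u_\pm(f_j/\lambda_j)^\#\ :\ 0\le j\le 3m\,\big\rangle.$$

Since $\lambda_j=1+f_j^2$, direct multiplication gives
$$u_-(f_j/\lambda_j)^{-1}\,u_+(f_j)\,u_-(f_j)\,u_+(f_j/\lambda_j)^{-1}=\operatorname{diag}(\lambda_j,\lambda_j^{-1}).$$
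Hence $h_j=\operatorname{diag}(\lambda_j,\lambda_j^{-1})^\#$ lies in $G$. The group $K$ acts on diagonal matrices by permuting their entries. So $h_j=\operatorname{diag}(\mu_j,\mu_j^{-1})$ for a positive continuous function $\mu_j$ on $X$, and at every point some $\mu_j^2$ equals $2$ or $1/2$. This proves the assertion about non-scalar values. It also shows that
$$\prod_{j=0}^{3m}(2-\mu_j^2)(2-\mu_j^{-2})=0\quad\text{identically on }X.\tag{1}$$

It remains to prove that $G$ is perfect. Fix an index $i$ and a sign $\epsilon$. Let $A$ be the additive group of continuous functions $\phi:X\to\mathbb R$ that vanish outside $U_i$ and satisfy $u_\epsilon(\phi)^\#\in G$. Let $\theta:A\to G^{ab}$ be the homomorphism sending $\phi$ to the class of $u_\epsilon(\phi)^\#$.

Conjugation by $h_j^{\pm1}$ shows that $A$ is closed under multiplication by $\mu_j^{\pm2}$, and that $\theta(\mu_j^{\pm2}\phi)=\theta(\phi)$. Therefore
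$$\theta\big((2-\mu_j^{\pm2})\phi\big)=2\theta(\phi)-\theta(\phi)=\theta(\phi).$$
Applying this once for each factor in (1) gives $\theta(\phi)=\theta(0)=0$. So every generator of $G$ is trivial in $G^{ab}$. ∎

*Proof of Theorem A.* Take $G$ from Lemma 3.2 and let $g_1,\dots,g_m\in G$. Choose $x$ as in Lemma 3.1. Evaluation at $x$ gives a homomorphism $G\to PSL_2(\mathbb R)$ that kills every $g_i$ and has nontrivial image.

The image is finitely generated and linear, hence residually finite by Mal'cev's theorem. It therefore has a finite simple quotient, which is nonabelian because $G$ is perfect.

The property just proved passes to any group that maps onto $G$. Now apply (F2), noting that $4(3m+1)=12n-8$. The last assertion follows from (F3). ∎

## 4. Proof of Theorem B

To handle free generators we use a degree argument, which needs a compact target group. We may assume $m\ge1$.

Let $K=(\mathbb Z/3)^2$ and $\omega=e^{2\pi i/3}$. The two generators of $K$ act on
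$$X=S^{16m+1}\times S^{16m+1}$$
by multiplication by $\omega$ on the respective factors. The quotient $B=X/K$ is a closed oriented manifold.

The generators act on complex $3\times3$ matrices, and on $SU(3)$, by conjugation by $C=\operatorname{diag}(1,\omega,\omega^2)$ and by the cyclic permutation matrix $S$. These matrices commute up to a primitive cube root of unity. The eight matrices $C^aS^b$ with $(a,b)\ne(0,0)$ in $(\mathbb Z/3)^2$ form a basis of the space $V$ of traceless matrices. The group $K$ acts on them by its eight nontrivial characters.

Regard these characters as the nonzero elements $\chi\in H^1(K;\mathbb F_3)$. The first Chern class of $\chi$ modulo 3 is, up to sign, its Bockstein $\beta\chi$. The classes $\beta\chi$ are the nonzero linear forms in a polynomial subring of $H^*(K;\mathbb F_3)$ on two generators. Hence
$$e:=\prod_{\chi\ne0}(\beta\chi)^m\ne0\quad\text{in }H^{16m}(K;\mathbb F_3).\tag{2}$$
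Since $X$ is $16m$-connected, the map $H^{16m}(K;\mathbb F_3)\to H^{16m}(B;\mathbb F_3)$ is injective. So the bundle $E=(X\times V^m)/K$ has nonzero mod 3 Euler class $e(E)$.

Let $\mathcal G$ be the group of continuous equivariant maps $X\to SU(3)$. A point $(x,z)\in X\times SU(3)^c$ defines a homomorphism $\mathcal G*F_c\to SU(3)$: evaluate elements of $\mathcal G$ at $x$, and send the free generators to the coordinates of $z$. Write $r(x,z)$ for the image of an element $r$. The map $(x,z)\mapsto r(x,z)$ is equivariant for the diagonal action of $K$.

**Lemma 4.1.** *Let $r_1,\dots,r_{c+m}\in\mathcal G*F_c$. Suppose that $r_1,\dots,r_c$ map to the standard basis under $\mathcal G*F_c\to F_c\to\mathbb Z^c$. Then there is a point $(x,z)$ at which every $r_i(x,z)$ is scalar.*

*Proof.* Consider the closed oriented manifold $M=(X\times SU(3)^c)/K$, its bundle projection $q:M\to B$, and the section $\Sigma=(X\times\{1\})/K$. Define $\Phi:M\to M$ by
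$$\Phi[x,z]=[x,r_1(x,z),\dots,r_c(x,z)].$$

Gerstenhaber and Rothaus [GR] proved the following. If $H$ is a compact connected Lie group, then $c$ words in $c$ variables with coefficients in $H$ define a self-map of $H^c$ of degree $(\det A)^{\operatorname{rank}H}$, where $A$ is the matrix of exponent sums. Thus $\Phi$ has degree one on each fibre. Since $q\Phi=q$, it has degree one on $M$.

Use $\mathbb F_3$ coefficients, and let $\tau\in H^{8c}(M)$ be Poincaré dual to $\Sigma$. The class $\Phi^*\tau$ restricts to zero on the open set $M_1=M\setminus\Phi^{-1}(\Sigma)$.

The traceless parts of $r_{c+1},\dots,r_{c+m}$ define a section of $q^*E$. The class $q^*e(E)$ restricts to zero on the open set $M_2$ where this section is nonzero.

If the lemma fails, then $M=M_1\cup M_2$, and so $\Phi^*\tau\smile q^*e(E)=0$. By Poincaré duality there is $\eta\in H^*(B)$ with $\langle e(E)\eta,[B]\rangle\ne0$. Then
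$$0=\big\langle\Phi^*\tau\smile q^*(e(E)\eta),[M]\big\rangle=\big\langle\Phi^*\big(\tau\smile q^*(e(E)\eta)\big),[M]\big\rangle=\pm\langle e(E)\eta,[B]\rangle,$$
a contradiction. ∎

**Lemma 4.2.** *There is a finitely generated perfect subgroup $G\le\mathcal G$ such that at each point of $X$ some element of $G$ is non-scalar.*

*Proof.* Consider the one-parameter subgroups of $SU(3)$ conjugate to $t\mapsto\operatorname{diag}(e^{it},e^{-it},1)$. Their derivatives at $0$ span a nonzero ideal of $\mathfrak{su}(3)$, hence all of it. Choose a finite set $\Xi$ of them whose derivatives span. Their images generate an open subgroup, which is all of $SU(3)$ by connectedness.

We have
$$\operatorname{diag}(\zeta,\zeta^{-1},1)=\operatorname{diag}(\zeta,1,\zeta^{-1})\operatorname{diag}(1,\zeta^{-1},\zeta).$$
So for each $\xi\in\Xi$ there are $a_\xi,b_\xi\in SU(3)$ such that
$$\xi(t)=a_\xi\,\xi(t)\,a_\xi^{-1}\cdot b_\xi\,\xi(t)\,b_\xi^{-1}\quad\text{for all }t\in\mathbb R.\tag{3}$$
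Fix an expression of each $a_\xi$ and each $b_\xi$ as a product $\xi_1(t_1)\cdots\xi_l(t_l)$ with all $\xi_\nu\in\Xi$. Let $T\subset\mathbb R$ be the finite set consisting of $1$ and all the parameters that occur.

Choose a finite partition of unity $\{\psi_j\}$ on $X$ subordinate to open sheets $U_j$. Choose continuous functions $f_j:X\to[0,1]$ equal to $1$ on $\operatorname{supp}\psi_j$ and to $0$ outside $U_j$. Define
$$G=\big\langle\,\xi(tf_i\psi_j)^\#\ :\ \xi\in\Xi,\ t\in T,\ \text{all }i,j\,\big\rangle.$$
The map $\xi(tf_i\psi_j)$ lives on both $U_i$ and $U_j$, and we use each sheet in turn.

Working on $U_i$ gives
$$\xi(tf_i)^\#=\prod_j\xi(tf_i\psi_j)^\#\in G.\tag{4}$$
At each point some $f_i$ equals $1$, and there $\xi(f_i)^\#$ takes the non-scalar value $\xi(1)$.

Now fix $\gamma=\xi(tf_i\psi_j)$ and work on $U_j$. In the chosen expressions for $a_\xi$ and $b_\xi$, replace each $t_\nu$ by $t_\nu f_j$. This gives maps $a,b:X\to SU(3)$ that live on $U_j$ and equal $a_\xi,b_\xi$ on $\operatorname{supp}\psi_j$. By (4), both $a^\#$ and $b^\#$ lie in $G$.

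The identity $\gamma=a\gamma a^{-1}\cdot b\gamma b^{-1}$ holds on $\operatorname{supp}\psi_j$ by (3), and elsewhere because $\gamma=1$. So the generator $\gamma^\#$ is a product of two of its own conjugates in $G$. It is therefore trivial in $G^{ab}$. ∎

*Proof of Theorem B.* Take $G$ from Lemma 4.2, and suppose that $c+m$ elements normally generate $G*F_c$. Their images generate $\mathbb Z^c$. After Nielsen transformations, which preserve the subgroup they generate, they satisfy the hypothesis of Lemma 4.1.

That lemma gives a homomorphism $G*F_c\to PU(3)$ that kills all $c+m$ elements. It is nontrivial on $G$ by Lemma 4.2, a contradiction. Thus $sw(G)\ge m+1=n$. Apply (F2) and (F1). ∎

## 5. Proof of Theorem C

We repeat the construction in large characteristic. The relations that give property (T) are of the Kac–Moody–Steinberg type studied by Ershov and Jaikin-Zapirain, and we use their criterion.

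**Criterion** [EJ, Theorem 1.2]. *Let $\Gamma$ be generated by finite subgroups $H_1,\dots,H_d$, where $d\ge2$, and let $\varepsilon<1/(d-1)$. Suppose that for all $i\ne j$, in every unitary representation of $\langle H_i,H_j\rangle$ without nonzero invariant vectors, any $H_i$-fixed unit vector and any $H_j$-fixed unit vector have inner product of modulus at most $\varepsilon$. Then $\Gamma$ has property (T).*

By (F3) we may assume $m\ge1$. Keep $K$ and $X$ from Section 4. Choose a $K$-invariant triangulation $\Delta$ of $X$, fine enough that each vertex $v$ has edge distance at least 4 from $kv$ for all $k\ne1$. Let $I$ be its vertex set, and let $N(v)$ consist of $v$ and its neighbours.

Fix a prime $p>(3|I|)^2$ and an algebraic closure $\mathbb F$ of $\mathbb F_p$. Define the affine algebraic set
$$Z=\Big\{x\in\mathbb F^I:\ \sum_vx_v=1,\ \ \operatorname{supp}x\text{ is a simplex of }\Delta\Big\}.$$
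The group $K$ acts on $Z$ by permuting coordinates. The sets
$$U_v=\{x\in Z:\operatorname{supp}x\cap N(v)\ne\emptyset\}$$
cover $Z$. They are sheets, because a point of $U_v\cap U_{kv}$ would give a path of length at most 3 from $v$ to $kv$. In particular $K$ acts freely.

Let $K$ act on $SL_3(\mathbb F)$ by conjugation by $C$ and $S$, where $\omega\in\mathbb F$ is now a primitive cube root of unity.

**Lemma 5.1.** *Any $m$ equivariant morphisms $Z\to SL_3(\mathbb F)$ are simultaneously scalar at some point.*

*Proof.* We use standard properties of étale cohomology and Chern classes with coefficients $\mathbb F_3\cong\mu_3$; see [Mi] and [SGA5, Exposé VII].

The set $Z$ is the union of the affine spans of the maximal simplices of $\Delta$. Every nonempty intersection of these spans is an affine space, and hence is $\mathbb F_3$-acyclic. This closed cover has the same nerve as the cover of $\Delta$ by its maximal simplices. The Mayer–Vietoris spectral sequence therefore gives
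$$H^*_{\text{ét}}(Z;\mathbb F_3)\cong H^*(X;\mathbb F_3).$$
In particular $Z$ is connected, and its cohomology vanishes in degrees $1,\dots,16m$.

The map $Z\to Z/K$ is a finite étale Galois cover. By the Hochschild–Serre spectral sequence,
$$H^{16m}(K;\mathbb F_3)\longrightarrow H^{16m}_{\text{ét}}(Z/K;\mathbb F_3)$$
is injective.

The line bundle on $Z/K$ associated with a character $\chi$ has first Chern class equal, up to sign, to the image of $\beta\chi$. This follows by mapping the sequence $1\to\mu_3\to\mu_9\to\mu_3\to1$ to the Kummer sequence. As before, $\mathfrak{sl}_3(\mathbb F)$ is the sum of the eight nontrivial characters. So by (2), the bundle $(Z\times\mathfrak{sl}_3(\mathbb F)^m)/K$ has nonzero top Chern class.

Every section of this bundle therefore vanishes at some $\mathbb F$-point. Apply this to the traceless parts of the given morphisms. ∎

Write $e_{ij}(t)$ for the elementary matrices. Let $G$ be generated by the $3|I|$ equivariant morphisms
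$$e_{12}(x_v)^\#,\quad e_{23}(x_v)^\#,\quad e_{31}(x_v)^\#\qquad(v\in I).$$

**Weight.** At each point of $Z$ some coordinate $x_v$ is nonzero, so some generator is non-scalar there. By Lemma 5.1, any $m$ elements of $G$ are killed by a nontrivial homomorphism to $PSL_3(\mathbb F)$. Hence $w(G)\ge n$.

**Perfectness.** For $a,b,c\in N(v)$, all the maps in the identity
$$\big[[e_{12}(x_v),e_{23}(x_a)],\,[e_{31}(x_b),e_{12}(x_c)]\big]=e_{12}(x_vx_ax_bx_c)$$
live on $U_v$. Thus $e_{12}(x_vx_ax_bx_c)^\#\in[G,G]$. Wherever $x_v\ne0$ we have $\sum_{a\in N(v)}x_a=1$. Multiplying over all $a,b,c\in N(v)$ therefore gives $e_{12}(x_v)^\#\in[G,G]$. Cyclically permuting the matrix indices deals with the other generators.

**Property (T).** The group $K$ permutes the three subgroups $e_{12}(\mathbb F)$, $e_{23}(\mathbb F)$, $e_{31}(\mathbb F)$. So every value of every generator lies in one of them. Any two of these subgroups lie in a common conjugate of the upper unitriangular group. Checking pointwise, any two generators $s,t$ satisfy
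$$s^p=t^p=[[s,t],s]=[[s,t],t]=1.\tag{5}$$

Define a finitely presented group $\Gamma$ on the same $3|I|$ generators. Impose the relations (5) and, for each generator, one relation valid in $G$ that expresses it as a product of commutators. Then $\Gamma$ is perfect and maps onto $G$, so $w(\Gamma)\ge n$.

In $\Gamma$, any two distinct generators $s,t$ generate a quotient of the Heisenberg group of order $p^3$. In a nontrivial one-dimensional representation of that group, either $s$ or $t$ has no nonzero fixed vector. Every other nontrivial irreducible representation is realized on $\ell^2(\mathbb F_p)$, with $s$ acting by translation and $t$ by multiplication by a nontrivial character. The two fixed lines are then spanned by a constant function and a delta function. The corresponding unit vectors have inner product of modulus $p^{-1/2}$.

Decomposing into irreducibles and applying the Cauchy–Schwarz inequality verifies the criterion with $\varepsilon=p^{-1/2}<1/(3|I|-1)$. So $\Gamma$ has property (T), and (F3) completes the proof. ∎

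## 6. Three- and four-manifolds

We use the following published results.

- **Lickorish** [Li, Theorem 3]. Every perfect group with a finite balanced presentation is the fundamental group of the complement of a compact contractible smooth 4-manifold in $S^4$.
- **Myers** [My, Theorem 1.1], together with Thurston's hyperbolization theorem. Every knot in a closed connected orientable 3-manifold is homotopic to a knot with finite-volume hyperbolic complement.
- **Thurston** [Th]. All but finitely many Dehn fillings of such a complement are hyperbolic. Their volumes are strictly smaller than that of the complement and converge to it.

*Proof of Theorem D.* Take $\Gamma$ from Theorem B. Choose a compact contractible $W_0\subset S^4$ whose complement has fundamental group $\Gamma$, and put $\Sigma=\partial W_0$. Van Kampen's theorem, applied to $S^4$, shows that the image of $\pi_1\Sigma$ normally generates $\Gamma$. By (F1), $sw(\pi_1\Sigma)\ge n$.

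The manifold $N=Y\#\Sigma$ is homology cobordant to $Y$. Its group maps onto $\pi_1\Sigma$, so $sw(\pi_1N)\ge n$.

Next we pass to hyperbolic manifolds by a cobordism of the kind used in [Au, ST]; compare [IPT, Remark 1.7]. Attach a 1-handle to $N\times[0,1]$, so that the upper boundary becomes $N\#(S^1\times S^2)$. In this boundary choose a knot with hyperbolic complement that is homotopic to $S^1\times\{\mathrm{pt}\}$. Attach a 2-handle along it, obtaining a cobordism $W_1$ from $N$ to a manifold $Y'$. Varying the framing gives hyperbolic manifolds $Y'$ with infinitely many different volumes.

The attaching circle is homotopic to one that cancels the 1-handle, so $N\hookrightarrow W_1$ is a homotopy equivalence. By Lefschetz duality, $W_1$ is a homology cobordism. Viewed from $Y'$, it has only a 2-handle and a 3-handle. Hence $\pi_1Y'$ maps onto $\pi_1W_1\cong\pi_1N$, and $sw(\pi_1Y')\ge n$. If $Y=S^3$, then $Y'$ bounds the contractible manifold $W_0\cup_\Sigma W_1$.

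Assertion 1 follows from $S_D(Y')\ge w(\pi_1Y')\ge sw(\pi_1Y')$.

For assertion 2, take a handle decomposition of $W$ with $h_i$ handles of index $i$. Cancelling extra 0-handles and all 4-handles does not increase $h_1$, so we may assume $h_0=1$ and $h_4=0$. Turning the decomposition upside down shows that $\pi_1W$ is obtained from $\pi_1Y'*F_{h_3}$ by imposing $h_2$ relations. Therefore
$$n+h_3\le w(\pi_1Y'*F_{h_3})\le h_2+w(\pi_1W).$$
Since $h_2-h_3=\chi(W)-1+h_1$, we obtain
$$n\le\chi(W)-1+h_1+w(\pi_1W).$$
In general $w(\pi_1W)\le h_1$, which gives the first bound. If $W$ is simply connected, then $w(\pi_1W)=0$ and $\chi(W)-1\le b_2(W)$, which gives the second. ∎

Finally, the weight bound for the surgery number is attained at every value.

**Proposition 6.1.** *For every $n\ge1$ there is an integral homology 3-sphere $Y$ with $w(\pi_1Y)=S_D(Y)=n$.*

*Proof.* By Theorem A there is a finitely generated perfect group $P$ of weight $n$. Choose normal generators $g_1,\dots,g_n$, and extend them by conjugates to a generating set $g_1,\dots,g_d$. For $j>n$ write
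$$g_j=u_j\,g_{i(j)}\,u_j^{-1},$$
where $i(j)\le n$ and $u_j$ is a word in $g_1,\dots,g_d$.

The group presented by these $d$ generators and $d-n$ relations is the group of the exterior of $n$ disjoint ribbon discs in $B^4$. To construct the discs, join $d$ trivial discs by $d-n$ bands that follow the words $u_j$; see [GS, §6.2]. The boundary $M$ of this exterior is 0-surgery on an $n$-component link $L$ with zero linking numbers. The exterior has handles of index at most 2, so $\pi_1M$ maps onto its group, and hence onto $P$.

Since $P$ is perfect, the kernel of $\pi_1M\to P$ maps onto $H_1(M)=\mathbb Z^n$. Choose disjoint knots $J_1,\dots,J_n$ in $S^3\setminus L$ that represent elements of this kernel and satisfy $\operatorname{lk}(J_i,L_j)=\delta_{ij}$. Crossing changes among the $J_i$ preserve their homotopy classes in $S^3\setminus L$. So we may assume that $J=\bigcup J_i$ is an unlink in $S^3$.

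Let $Y$ be obtained by 0-surgery on $L$ and $(-1)$-surgery on $J$. The linking matrix
$$\begin{pmatrix}0&I_n\\I_n&-I_n\end{pmatrix}$$
is unimodular, so $Y$ is a homology sphere. The epimorphism $\pi_1(M\setminus J)\to P$ kills the meridians and longitudes of $J$, so it factors through $\pi_1Y$. Blowing down $J$ presents $Y$ as surgery on an $n$-component link. Thus
$$n=w(P)\le w(\pi_1Y)\le S_D(Y)\le n.\qquad∎$$
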